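\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rthm}{Theorem}
\newtheorem{rcor}[rthm]{Corollary}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbV}{\mathbb{V}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Qbar}{\ov{\bbQ}}
\newcommand{\hO}{\widehat{\sO}}
\newcommand{\hBB}{h_{\mathrm{BB}}}
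\newcommand{\Jab}{J_{\mathrm{ab}}}
\DeclareMathOperator{\Ce}{Ce}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ord}{ord}

\title[Uniform boundedness for torsion Ceresa cycles]{Uniform boundedness for torsion Ceresa cycles using points of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if the Ceresa cycle of a complex curve is torsion in the Chow group, then its order in the intermediate Jacobian modulo the abelian part is bounded in terms of the genus alone. This follows from a description of all subvarieties of the moduli space in which such curves are Zariski dense. Without any non-degeneracy assumption, we reduce the problem to points of bounded height by showing that the vanishing of the Beilinson--Bloch height propagates along the torsion locus of the Ceresa normal function. Points of bounded height are treated using Hodge--Tate periods.
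\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A generic sequence of points of bounded height on a variety turns its function field into a globally valued field. Following Hrushovski, Hultberg \cite{Hul} used this to extend the new gap principle of Gao--Ge--K\"uhne \cite{GGK} to semiabelian varieties. The gap principle for abelian varieties is now known in every characteristic \cite{LLY}, and the uniform Mordell--Lang conjecture is known for semiabelian varieties \cite{HLY}. These bounds do not depend on any field of definition, and they all concern points of algebraic groups. In this article we prove a bound of the same kind for cycles of higher codimension, where there is no ambient algebraic group.

Let $C$ be a smooth projective complex curve of genus $g\geq 3$. Embed it in its Jacobian using a divisor class $\xi$ with $(2g-2)\xi=K_C$. The Ceresa cycle is $\Ce(C)=[C]-[-1]_*[C]$. We call $C$ \emph{Ceresa torsion} if $\Ce(C)$ is torsion in $\mathrm{CH}_1(\Jac C)$. The Abel--Jacobi map sends $\Ce(C)$ to a point $\nu(C)$ of the complex torus
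\[
 J(V_C)=V_{C,\bbC}/(F^0+V_{C,\bbZ}),\qquad V_C=\big(\textstyle\bigwedge^3H_1(C)\big)(-1)\big/H_1(C).
\]
Let $\Jab(C)\subset J(V_C)$ be the abelian variety attached to the largest rational Hodge substructure of $V_C$ of type $\{(-1,0),(0,-1)\}$. It is zero if, for instance, $\Jac C$ has Mumford--Tate group $\mathrm{GSp}_{2g}$. Our main result is the following.

\begin{rthm}[Uniform boundedness]\label{thm:uniform}
For every $g\geq3$ there is an integer $N(g)\geq 1$ such that
\[
 N(g)\cdot\nu(C)\in\Jab(C)
\]
for all Ceresa torsion curves $C$ of genus $g$ over $\bbC$. In particular, the Ceresa torsion curves with $\Jab(C)=0$ lie on finitely many components of the torsion locus of $\nu$.
\end{rthm}

The abelian part cannot be omitted. Laga and Shnidman \cite{LS} found a pencil of genus $3$ curves whose Ceresa torsion members correspond to the torsion points of an elliptic curve. We show that this kind of example is the only obstruction.

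A closed irreducible subvariety $T$ of the moduli space $M_{g,\bbC}$ is called \emph{special} if the following holds on some smooth variety $S$ that carries a family of curves and is generically finite and dominant over $T$. There are a subvariation $W\subset V$ of type $\{(-1,0),(0,-1)\}$ and an integer $n\geq 1$ such that $n\nu$ is a section of the abelian scheme $J(W)$ whose Betti map is generically submersive. The case $W=0$ means that $\nu$ is torsion on $T$. The points where $\nu$ is torsion are Zariski dense in every special subvariety.

\begin{rthm}\label{thm:special}
Let $T\subset M_{g,\bbC}$ be any closed irreducible subvariety in which the Ceresa torsion curves are Zariski dense. Then $T$ is special.
\end{rthm}

Fix an embedding of $M_g$ into a projective space. We obtain a bound of the same shape as the new gap principle.

\begin{rcor}\label{cor:degree}
There is a constant $c(g)$ with the following property. Let $T\subset M_{g,\bbC}$ be a closed irreducible subvariety on which $\nu$ is not torsion and whose very general member satisfies $\Jab=0$. Then the Ceresa torsion curves in $T$ lie in a proper closed subset of degree at most $c(g)\deg T$.
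\end{rcor}

The closest earlier work is due to Gao--Zhang and Kerr--Tayou. Gao and Zhang \cite{GZ} prove a lower bound for the Beilinson--Bloch height on a dense open subset of $M_g$. The non-degeneracy behind it was also proved by Hain \cite{Hai}. It follows that this open subset contains only finitely many Ceresa torsion curves of any given degree over $\bbQ$. Kerr and Tayou \cite{KT} show that the torsion locus of $\nu$ has finitely many components of \emph{positive dimension} with generic Mumford--Tate group $\mathrm{GSp}_{2g}$. Certain families of covers are treated in \cite{BDDS} by means of the relative Manin--Mumford theorem of Gao--Habegger \cite{GH}.

Theorem \ref{thm:uniform} is proved by noetherian induction, so it requires Theorem \ref{thm:special} for every subvariety. This includes the subvarieties on which the Betti map of $\nu$ degenerates, where no height inequality holds. We handle them by moving each Ceresa torsion curve inside the torsion locus of $\nu$ to a curve of bounded height. We do not know that the new curve is Ceresa torsion. The next theorem says that it keeps the two properties we need.

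\begin{rthm}\label{thm:propagation}
Consider a family of curves of genus $g\geq 3$ over an irreducible variety $Y$ over $\Qbar$. Suppose that $\nu$ is torsion on $Y$ and that the fibre at one point of $Y(\Qbar)$ is Ceresa torsion. Then the Beilinson--Bloch height and all $\bbQ_\ell$-adic Ceresa classes vanish at every point of $Y(\Qbar)$.
\end{rthm}

It remains to deal with points of bounded height and unbounded degree. Normalize Hodge--Tate weights so that $\bbQ_p(1)$ has weight $1$. Let $\bbE$ be a lisse $\bbQ_p$-sheaf on a smooth variety over a number field which is de Rham at all places above $p$. Call $\bbE$ \emph{nonnegative} if its weights at all these places are nonnegative, and write $\bbE^+$ for the largest nonnegative lisse subsheaf. This applies in particular to Galois representations.

\begin{rthm}\label{thm:bounded}
Let $S$ be a smooth geometrically connected quasi-projective variety over a number field, with a Weil height $h$ coming from a projective embedding. Let $\bbE$ be a lisse $\bbQ_p$-sheaf on $S$ which is de Rham above $p$ and has connected algebraic monodromy group. Then for every $H$ the set
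\[
 \{x\in S(\Qbar)\ |\ h(x)\leq H,\ (\bbE_x)^+\neq(\bbE^+)_x\}
\]
is not Zariski dense.
\end{rthm}

The proof is guided by globally valued fields, applied to the function field of the universal cover of $S$. A generic sequence of counterexamples would force a Hodge--Tate period to vanish at a set of $p$-adic places of positive measure. We rule this out directly with Siegel's lemma and the product formula.

Several ideas come from elsewhere. Approximating Hodge--Tate periods by functions of finite level is due to Scholze \cite{Sch15}. Lawrence and Venkatesh \cite{LV} used $p$-adic period maps to prove non-density over a fixed number field. The description of local heights by monodromy goes back to Beilinson \cite{Bei}. The passage from Betti forms to height inequalities follows \cite{DGH}, \cite{YZ} and \cite{GZ}.

Our constants are not effective. We also need the cycle itself to be torsion: the method does not treat curves for which only $\nu(C)$ is known to be torsion.

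\subsection{Organization of the paper}

Section \ref{sec:prelim} collects facts on the Ceresa normal function and its height. In Section \ref{sec:heights} we prove Theorem \ref{thm:propagation} and carry out the reduction to bounded height. Section \ref{sec:padic} is independent of the preceding ones and contains the proof of Theorem \ref{thm:bounded}. In Section \ref{sec:proof} we deduce Theorem \ref{thm:special}, Theorem \ref{thm:uniform} and Corollary \ref{cor:degree}.

\section{Preliminaries on the Ceresa cycle}\label{sec:prelim}

Fix $g\geq 3$ and an embedding $\Qbar\subset\bbC$. Let $\sM$ be the moduli stack of smooth curves of genus $g$ over $\bbZ$. Objects on $\sM$ keep their names when pulled back to the base of a family.

\subsection{Realizations}

The map $x\mapsto(2g-2)x-K_C$ is defined over $\sM$, and hence so is the cycle $[2g-2]_*\Ce(C)$. After rescaling, its realizations give extensions
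\[
 0\to V\to E\to\bbQ\to0,\qquad 0\to\bbV_\ell\to\bbE_\ell\to\bbQ_\ell\to0,
\]
cf.\ \cite{HM}. The first is the admissible variation of rational mixed Hodge structure on $\sM_\bbC$ attached to $\nu$. The second consists of lisse sheaves on $\sM_{\bbZ[1/\ell]}$, and $\bbE_\ell$ becomes $E\otimes\bbQ_\ell$ over $\bbC$. Both $V$ and $\bbV_\ell$ are pure of weight $-1$.

The $\bbQ_\ell$-adic Ceresa class of a curve over a number field is the extension class of the stalk of $\bbE_\ell$. It vanishes if the curve is Ceresa torsion. We say that $\nu$ is \emph{topologically trivial} on a variety if $E$ splits there as a local system. This can be tested on $\bbE_\ell$, so it is invariant under automorphisms of $\bbC$.

\begin{lemma}\label{lem:fixed}
Consider a family over a smooth connected variety $Y$ on which $\nu$ is topologically trivial.
\begin{enumerate}
\item If $n\nu$ vanishes at one point, then it vanishes on $Y$. The same holds for any topologically trivial admissible normal function of weight $-1$.
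\item If the family is defined over a number field $F$ and the fibre at some $y\in Y(F)$ is Ceresa torsion, then $\bbE_\ell$ splits on $Y$ for every $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E^0\subset E$ be the invariants of the geometric monodromy. They form a constant subvariation by the theorem of the fixed part \cite{SZ}. They surject onto $\bbQ$, so $E/E^0$ is pure of weight $-1$. An integral Hodge class lifting $n$ at one point therefore lies in $E^0$, and so it extends to a Hodge class on all of $Y$. This proves (1).

For the same reason a Galois invariant lift of $1$ at $y$ lies in $E^0\otimes\bbQ_\ell$. It is then fixed by $\pi_1(Y)=\pi_1(Y_{\Qbar})\rtimes\Gal(\Qbar/F)$.
\end{proof}

The zero locus of an admissible normal function is algebraic \cite{BP13}.

\begin{lemma}\label{lem:field}
Consider a family over a smooth variety $S$ over $\Qbar$. An irreducible component $Y$ of the zero locus of $n\nu$ that contains a point $x\in S(\Qbar)$ is defined over $\Qbar$.
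\end{lemma}

\begin{proof}
For $\sigma\in\mathrm{Aut}(\bbC/\Qbar)$, the variety $\sigma Y$ contains $x$, and $\nu$ is topologically trivial on a desingularization of it. By Lemma \ref{lem:fixed}, $n\nu$ vanishes on $\sigma Y$. Hence it vanishes on the $\Qbar$-Zariski closure of $Y$. This closure is irreducible, so it equals $Y$.
\end{proof}

\begin{lemma}\label{lem:W}
Consider a family over a smooth connected complex variety $S$. There is a smallest local subsystem $W\subset V$ such that $E/W\to\bbQ$ splits as a map of local systems. It is a subvariation of Hodge structure. Moreover, $W\otimes\bbQ_p$ is the smallest local subsystem of $V\otimes\bbQ_p$ with the analogous property.
\end{lemma}

\begin{proof}
Let $\pi=\pi_1(S(\bbC))$, and let $I$ be the image of the restriction map $\Hom_\pi(E,V)\to\End_\pi(V)$. It is a Hodge substructure by the theorem of the fixed part. Hence $W=\bigcap_{\varphi\in I}\ker\varphi$ is a subvariation.

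Recall that $V$ is a semisimple local system. A basis of $I$ embeds $V/W$ as a direct summand of a power of $V$. So $V\to V/W$ extends to $E$, which means that $E/W$ splits. Conversely, if $E/W'$ splits, then an equivariant projector of $V$ with kernel $W'$ lies in $I$, and $W\subset W'$. The construction commutes with extension of scalars.
\end{proof}

\subsection{The Beilinson--Bloch height}

We write $\hBB(C)$ for the Beilinson--Bloch height of the Ceresa cycle of a curve over $\Qbar$. It is proportional to the height of the Gross--Schoen cycle and vanishes if $C$ is Ceresa torsion \cite[\S1.5]{Zha}. We rescale it by a positive constant depending only on $g$ so that \eqref{eq:zhang} below holds.

The identification $J(V)=V_\bbR/V_\bbZ$ turns $\nu$ locally into a real analytic map $b_\nu$ with values in a fixed real vector space. This is the \emph{Betti map}.

\begin{theorem}[Gao--Zhang \cite{GZ}]\label{thm:GZ}
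Let $S$ be a smooth quasi-projective variety over a number field carrying a family of pairs $(C,\xi)$. There is an adelic $\bbQ$-line bundle on $S$, in the sense of \cite{YZ}, whose height function is $\hBB$. Its curvature form $\beta$ is semipositive, and the kernel of $\beta$ at each point is the kernel of $db_\nu$.
\end{theorem}

The description of $\beta$ rests on work of Hain. We need a version of the height inequality of \cite{GZ} with auxiliary coordinates.

\begin{proposition}\label{prop:inequality}
Let $S$ be as in Theorem \ref{thm:GZ} and geometrically connected. Let $z\colon S\to\bbP^e$ be a morphism. Suppose that some $y\in S(\bbC)$ is isolated in its fibre under $(b_\nu,z)$. Then there are $\epsilon,c>0$ such that
\[
 \hBB(x)+h(z(x))\geq\epsilon h(x)-c
\]
for all algebraic points $x$ of a dense open subset of $S$.
\end{proposition}

\begin{proof}
Near $y$, lift $\nu$ to a holomorphic map $\wt\nu$ with values in $V_\bbC$. Consider the complex manifold $\{(s,v)\ |\ \wt\nu(s)-v\in F^0_s\}$ and the holomorphic map $(s,v)\mapsto(v,z(s))$ on it. The point $(y,b_\nu(y))$ is isolated in its fibre, so the map has discrete fibres near this point. Thus $(b_\nu,z)$ has discrete fibres near $y$. By the rank theorem it is an immersion somewhere. With $d=\dim S$, the semipositive form $\omega=\beta+z^*\omega_{\mathrm{FS}}$ therefore satisfies $\int\omega^d>0$.

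Let $\ov\sN$ be the sum of the bundle from Theorem \ref{thm:GZ} and $z^*\ov{\sO(1)}$. Let $\sN$ be its geometric part, and let $D$ be a boundary divisor with Green's function $g_D$. By definition there are model bundles $\sN_i$ and numbers $\epsilon_i\to0$ with $-\epsilon_iD\leq\sN-\sN_i\leq\epsilon_iD$, and the weights of the metrics differ by at most $\epsilon_ig_D$.

The metric of $\ov\sN$ thus has plurisubharmonic weights on $\sN_i+\epsilon_iD$ that are locally bounded above, so they extend across the boundary. On a smooth projective variety, the volume of a line bundle with a positive singular metric is at least the mass of the top power of the absolutely continuous part of its curvature \cite{Bou}. Hence
\[
 \mathrm{vol}(\sN+2\epsilon_iD)\geq\mathrm{vol}(\sN_i+\epsilon_iD)\geq\textstyle\int\omega^d .
\]
By continuity of the volume \cite[\S5.2]{YZ}, $\sN$ is big. The assertion is now the height inequality of \cite[\S5.3]{YZ} for adelic line bundles with big geometric part.
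\end{proof}

\subsection{The biextension}\label{sec:biextension}

Let $\sL$ be the $(8g+4)$-th power of the determinant of the Hodge bundle on the stack $\ov\sM$ of stable curves. Let $\sL^\times\to\sM$ be the associated $\bbG_m$-torsor. Zhang \cite{Zha} attaches a real number $\lambda(C)$ to a compact Riemann surface and a rational number $\lambda(G)$ to the weighted dual graph $G$ of a stable reduction. On $\sL_\bbC$ put
\[
 \|\cdot\|=e^{(8g+4)\lambda}\,\|\cdot\|_{\mathrm{Hodge}}.
\]
Let $K$ be a discretely valued field, and let $b\in\sL^\times(K)$ lie over a curve with stable reduction and graph $G$. Put
\[
 m(b)=\ord(b)-(8g+4)\lambda(G).
\]
Zhang's formula \cite[\S1.4]{Zha} says that, for $b\in\sL^\times(F)$ over a curve $C$ with stable reduction over a number field $F$,
\begin{equation}\label{eq:zhang}
 [F:\bbQ]\,\hBB(C)=\sum_{w\nmid\infty}m_w(b)\log Nw-\sum_{\sigma\colon F\to\bbC}\log\|\sigma b\|.
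\end{equation}
We use three facts over $\bbC$.

\smallskip\noindent\textbf{(B1)} \cite{HR}, \cite{dJ}. The metrized bundle $(\sL,\|\cdot\|)$ is isomorphic to the biextension bundle of $\nu$. Thus $\sL^\times(\bbC)$ carries a variation $B$ with graded pieces $\bbQ$, $V$, $\bbQ(1)$, such that $B/W_{-2}=E$ and $W_{-1}B=E^\vee(1)$. Multiplying a section of $\sL^\times$ by a unit $u$ changes the pullback of $B$ by the Kummer extension of $u$. Where $n\nu=0$, the bundle $\sL^{\otimes n}$ has a canonical holomorphic trivialization of norm $1$. The pullback of $B$ along an $n$-th root of it is the direct sum of its graded pieces.

\smallskip\noindent\textbf{(B2)} \cite[Theorem C]{dJS}. Consider a stable curve over a disc that is smooth away from $0$. Let $b$ be a section of $\sL^\times$ over the punctured disc that is meromorphic at $0$. Then $\log\|b(t)\|=(m(b)+o(1))\log|t|$.

\smallskip\noindent\textbf{(B3)} \cite{Pea}, \cite{BP19}. Over such a punctured disc there are sections $b$ for which $b^*B$ is admissible, and this property is preserved by multiplication by meromorphic units. Let $N\colon B\to B(-1)$ be the logarithm of the monodromy of $b^*B$. There is a lift $e\in B$ of $1$ with $Ne\in(W_{-2}B)(-1)=\bbQ$, and the number $\mu(N)=Ne$ does not depend on this lift. One has $\log\|b(t)\|=\mu(N)\log|t|+O(1)$. We choose signs so that the Kummer extension of $t$ has $\mu=1$.

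\smallskip
The ratio of a section as in (B2) and a section as in (B3) has polynomial growth, so it is meromorphic. Consequently, in the situation of (B2),
\begin{equation}\label{eq:disc}
 m(b)=\mu(N).
\end{equation}

\section{Heights along the torsion locus}\label{sec:heights}

\subsection{Local heights and monodromy}

We extend \eqref{eq:disc} to mixed characteristic. The point is that $\sL^\times$ is the complement of a relative normal crossings divisor in $\bbP(\sL\oplus\sO)$, and this stack is smooth and proper over all of $\bbZ$. So no prime has to be excluded.

\begin{lemma}\label{lem:Bell}
There is a filtered lisse sheaf $\bbB_\ell$ on $\sL^\times_{\bbZ[1/\ell]}$ with $\bbB_\ell/W_{-2}=\bbE_\ell$ and $W_{-1}\bbB_\ell=\bbE_\ell^\vee(1)$ that becomes $B\otimes\bbQ_\ell$ over $\bbC$.
\end{lemma}

\begin{proof}
Write $X=\sL^\times_{\bbZ[1/\ell]}$. The obstruction to a sheaf with the given subobject and quotient is the cup product of the two extension classes. It lies in $H^2(\pi_1(X),\bbQ_\ell(1))$, which injects into $H^2(X,\bbQ_\ell(1))$. It vanishes over $\bbC$ because $B$ exists.

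Thanks to the compactification, the higher direct images of $\bbQ_\ell$ under $X\to\mathrm{Spec}\,\bbZ[1/\ell]$ are lisse and commute with base change. We have $H^1(X_\bbC,\bbQ)=0$, since $H^1(\sM_\bbC,\bbQ)=0$ and $c_1(\sL)\neq0$ in $H^2(\sM_\bbC,\bbQ)$. We also have $H^2(\bbZ[1/\ell],\bbQ_\ell(1))=0$. By the Leray spectral sequence, $H^2(X,\bbQ_\ell(1))$ injects into $H^2(X_\bbC,\bbQ_\ell(1))$. So the obstruction vanishes.

Over $\bbC$, any two solutions differ by an element of $H^1(X_\bbC,\bbQ_\ell(1))=0$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $K$ be a finite extension of $\bbQ_q$ with $q\neq\ell$, and let $b\in\sL^\times(K)$ lie over a curve with stable reduction. Let $N$ be the monodromy operator of the inertia action on $b^*\bbB_\ell$. Then $\mu(N)$ is defined by the recipe in \emph{(B3)} and equals $m(b)$.
\end{lemma}

\begin{proof}
Let $\ov b$ be the reduction of $b$ in $\bbP(\sL\oplus\sO)$. Let $t_1,\dots,t_r$ be equations for the boundary branches in the strict henselization at $\ov b$, and let $n_i=\ord(t_i(b))$. The $n_i$ record the edge lengths of the dual graph and the integer $\ord(b)$. Together with the stratum of $\ov b$ they determine $m(b)$.

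The generic points of the branches have characteristic $0$, so $\bbB_\ell$ is tame along them. By Abhyankar's lemma \cite[XIII, 5.3]{SGA}, its local monodromy is given by commuting operators attached to the roots of the $t_i$. If $N_i$ are their logarithms, then $N=\sum n_iN_i$.

The locus $t_1=\dots=t_r=0$ is smooth over $\bbZ$. It therefore contains a point of characteristic $0$, where the dual graph and the local monodromy operators $N_i$ are the same. Take a complex disc through a corresponding complex point, meeting the branches with orders $n_i$. It has the same invariant $m$, and its monodromy operator is again $\sum n_iN_i$. Now apply \eqref{eq:disc}.
\end{proof}

\subsection{Propagation}

\begin{proof}[Proof of Theorem \ref{thm:propagation}]
Let $y_0\in Y(\Qbar)$ have a Ceresa torsion fibre. Any point can be joined to $y_0$ by an irreducible curve, so we may assume that $Y$ is a smooth curve. We may replace it by finite covers. The assertion on $\ell$-adic classes is Lemma \ref{lem:fixed}(2). Since $\hBB(y_0)=0$, it remains to show that $\hBB$ is constant on $Y(\Qbar)$.

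By (B1), after a finite cover there is a holomorphic section $s$ of $\sL^\times$ over $Y_\bbC$ of norm $1$ such that $s^*B$ is split. By (B2) it has polynomial growth at the punctures, so it is algebraic. Thus $\sL|_Y$ is trivial over $\bbC$ and hence over $\Qbar$. Every unit on $Y_\bbC$ is a constant times a unit defined over $\Qbar$. After scaling $s$, we may therefore assume that $s$, $y_0$ and the family are defined over a number field $F$. The local system $s^*B$ is still split. We evaluate \eqref{eq:zhang} at $b=s(y)$.

Let $v$ be a finite place of $F$, and choose $\ell$ prime to $v$. Since $\bbE_\ell$ and its dual split on $Y$, the sheaf $s^*\bbB_\ell$ is the direct sum of $\bbV_\ell$ and an extension $\kappa$ of $\bbQ_\ell$ by $\bbQ_\ell(1)$. As $s^*B$ is split, $\kappa$ is geometrically trivial. It therefore comes from $H^1(F,\bbQ_\ell(1))$. Let $y\in Y(F')$, where $F'/F$ is finite and the fibre at $y$ has stable reduction over $F'$. For a place $w$ of $F'$ above $v$, Lemma \ref{lem:local} gives
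\[
 m_w(s(y))=e(w/v)\,\ord_v(\kappa).
\]
So the contribution of the places above $v$ to $\hBB(y)$ does not depend on $y$.

Now let $\sigma\colon F\to\bbC$ be any embedding. On $Y_\sigma$ the normal function is topologically trivial and has a torsion value, so it is torsion by Lemma \ref{lem:fixed}(1). As above, on a finite cover of $Y_\sigma$ there is an algebraic section $s_\sigma$ of norm $1$ with $s_\sigma^*B$ split. Write $\sigma s=us_\sigma$. Since $s^*\bbB_\ell$ is geometrically split, the Kummer class of the algebraic unit $u$ is geometrically trivial. Thus $u$ has no zeros or poles at the punctures and is constant. Hence $\|\sigma s\|$ is constant, and the contribution of the embeddings above $\sigma$ does not depend on $y$ either.
\end{proof}

\subsection{Reduction to bounded height}

\begin{proposition}\label{prop:reduction}
Let $S$ be a smooth irreducible quasi-projective variety over $\Qbar$ with a family of pairs $(C,\xi)$. Suppose that the points of $S(\Qbar)$ with Ceresa torsion fibre are Zariski dense. Then there is a Zariski dense subset of $S(\Qbar)$ of bounded height on which all $\bbQ_\ell$-adic Ceresa classes vanish.
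\end{proposition}

\begin{proof}
After shrinking $S$, choose an \'etale map $(z_1,\dots,z_d)\colon S\to\bbG_m^d$. For each Ceresa torsion point $x\in S(\Qbar)$, choose $n$ with $n\nu(x)=0$ and a component $Y_x\ni x$ of the zero locus of $n\nu$. It is defined over $\Qbar$ by Lemma \ref{lem:field}. There is a subset $I\subset\{1,\dots,d\}$ such that $z_I\colon Y_x\to\bbG_m^I$ is dominant and generically finite. After passing to a Zariski dense set of $x$, we may assume that $I$ does not depend on $x$.

Near a general point $y$ of one $Y_x$, the fibre of $b_\nu$ through $y$ coincides with $Y_x$. So $y$ is isolated in its fibre under $(b_\nu,z_I)$. Proposition \ref{prop:inequality} gives a dense open subset $U\subset S$ on which
\[
 \epsilon h\leq\hBB+h\circ z_I+c.
\]

Let $\Sigma$ be the set of $y\in\bigcup_xY_x(\Qbar)$ such that $z_i(y)$ is a root of unity for all $i\in I$. It meets each $Y_x$ in a Zariski dense subset, so it is Zariski dense in $S$. On $\Sigma$ we have $h\circ z_I=0$. By Theorem \ref{thm:propagation}, $\hBB$ and the $\ell$-adic classes vanish there too. The set $\Sigma\cap U$ has the required properties.
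\end{proof}

\section{Local systems at points of bounded height}\label{sec:padic}

Let $S$ be as in Theorem \ref{thm:bounded}, of dimension $d$ over the number field $F$. We regard $S$ as a $\bbQ$-scheme, so that $S\otimes\bbQ_p$ is the disjoint union of the $S_{F_v}$ for $v\mid p$. After shrinking, $S$ is finite \'etale over a principal open subset of $\bbG^d_{m,\bbQ}$ with coordinates $z_i$. We also fix a finite surjective map $t\colon S\to\bbA^d_\bbQ$.

\subsection{Period functions}

Let $\wt S=\varprojlim S_j$ be the universal cover of $S$, where the $S_j$ are connected finite Galois covers. For $R\in p^{\mathbb N}$, let $U(R)$ be the affinoid in $(S\otimes\bbQ_p)^{\mathrm{an}}$ defined by $|t_i|\leq R$. Denote its preimages by $U_j(R)$ and $\wt U(R)$. A superscript $v$ indicates the part lying over $S_{F_v}$.

\begin{lemma}\label{lem:dense}
The pro-\'etale cover $\wt U(R)$ is affinoid perfectoid. In particular, $\bigcup_j\sO(U_j(R))$ is dense in $\hO(\wt U(R))$.
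\end{lemma}

\begin{proof}
Via $z$, the affinoid $U(R)$ is a rational subdomain of a finite \'etale cover of a rational subdomain of a large polydisc. It becomes affinoid perfectoid after adjoining all $p$-power roots of unity and of the $z_i$. The cover $\wt S$ is a limit of finite \'etale schemes over this tower. The claims follow from \cite[Lemmas 4.5, 4.6 and 4.10]{Sch13}.
\end{proof}

Let $\Omega$ be a completed algebraic closure of $\bbQ_p(t_1,\dots,t_d)$ with the Gauss norm. Let $\Phi_j$ be the finite fibre of $S_j$ over the tautological point of $\bbA^d(\Omega)$. We give $\Phi=\varprojlim\Phi_j$ the limit of the uniform probability measures. It is a finite union of torsors under $\Gal(\wt S/S)$, each carrying a multiple of the Haar measure. Its points lie in $\wt U(1)$.

On $\wt S$ the sheaf $\bbE$ is constant. In this section we write $E$ for its value and $\Gamma\subset\mathrm{GL}(E)$ for the monodromy group.

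\begin{lemma}\label{lem:period}
Suppose that $\bbE^+=0$, and let $e\in E$ be nonzero. There is a place $v\mid p$ such that for every $R$ there is a linear map $E\to\hO(\wt U^v(R))$, $e'\mapsto f_{e'}$, with the following properties.
\begin{enumerate}
\item The function $f_{e'}$ vanishes at every $\Qbar_p$-point where $e'$ lies in a subrepresentation of the local Galois group with nonnegative weights.
\item The function $f_e$ is nonzero almost everywhere on $\Phi^v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a de Rham local system, $\bbE\otimes\hO$ carries the functorial Hodge--Tate filtration by local direct summands, see \cite[Proposition 7.9]{Sch13} and \cite[\S2.2]{CS}. Its graded pieces are $\mathrm{gr}^{-i}D_{\mathrm{dR}}(\bbE)\otimes\hO(i)$, and the pieces with large $i$ are the subobjects. At a classical point it is the filtration of the Hodge--Tate decomposition. Let $\sQ(\bbE)$ be the quotient formed by the pieces with $i<0$. The functor $\sQ$ is exact.

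The module $\sQ(\bbE)(\wt U^v(R))$ is finite projective, so it is a direct summand of a free module. The image of $e'\in E$ thus has coordinates $f^{(1)}_{e'},\dots,f^{(a)}_{e'}$, and each of them satisfies (1).

The span $E'$ of $\Gamma e$ defines a nonzero subsheaf $\bbE'\subset \bbE$. Choose $v$ at which $\bbE'$ has a negative weight. Over $S_{F_v}$, the subbundle $\sQ(\bbE')\subset\sQ(\bbE)$ has positive rank and is generated by $E'$. Hence for $y\in\Phi^v$, the set of $\gamma\in\Gamma$ such that $\gamma e$ maps to $0$ in $\sQ(\bbE)_y$ lies in a proper Zariski closed subset of the algebraic monodromy group. As that group is connected, the set has Haar measure $0$.

So the vector $(f^{(i)}_e)_i$ is nonzero almost everywhere on $\Phi^v$. By Fubini's theorem, $f_{e'}=\sum c_if^{(i)}_{e'}$ satisfies (2) for almost all $c\in\bbZ_p^a$.
\end{proof}

\subsection{An auxiliary function}

The important feature of the next proof is that the exponential size of the auxiliary function does not depend on the level $j$.

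\begin{proposition}\label{prop:siegel}
Let $v\mid p$ and $H>0$. There is $R'$ with the following property. For every $f\in\hO(\wt U^v(R'))$ that is nonzero almost everywhere on $\Phi^v$, there are $\delta>0$ and a proper closed subset of $S$ containing the image of every $\wt x\in\wt S(\Qbar)$ such that
\begin{enumerate}
\item $h(t(\wt x))\leq H$, and
\item $|f(\tau\wt x)|\leq\delta$ for all $\tau\colon\Qbar\to\Qbar_p$ with $\tau\wt x\in\wt U^v(R')$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Choice of constants.} Put $\theta=[F_v:\bbQ_p]/[F:\bbQ]$ and $A=2(H+3)/\theta$. Choose successively $R\in p^{\mathbb N}$, $\alpha\in(0,1)$ and $R'\in p^{\mathbb N}$ with
\[
 H\leq\tfrac{\theta}{2}\log R,\qquad (d+2)\,\alpha\,(A+\log R)\leq1,\qquad R'^{\,\alpha}\geq Re^{A+2}.
\]
Scale $f$ so that $|f|\leq1$. Choose $\epsilon\in(0,1)$ such that $\{y\in\Phi^v\ |\ |f(y)|\leq\epsilon\}$ has measure at most $\alpha$. Put $\delta=\epsilon^{A+\log R}$.

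By Lemma \ref{lem:dense} there are $j$ and $\phi\in\sO(U_j(R'))$ with $|\phi-f|\leq\delta$ over $v$ and $\phi=1$ over the other places. Then $|\phi|\leq1$. If $D=\#\Phi_j$, then $|\phi|>\epsilon$ on a subset $\Phi'\subset\Phi_j$ with at least $(1-\alpha)D$ elements. Let
\[
 Z=\{y\in U_j(R)\ |\ |\phi(y)|\leq\delta\}.
\]

The ring $\sO(S_j)$ is finite and flat over $\bbQ[t]$. By the Quillen--Suslin theorem it has a basis $b_1,\dots,b_D$. For $\rho\in\{1,R,R'\}$, let $\|\cdot\|_\rho$ be the maximum of the Gauss norms of radius $\rho$ of the coordinates in this basis. It is equivalent to the supremum norm on $U_j(\rho)$.

The matrix $(b_i(y))_{i\leq D,\,y\in\Phi_j}$ is invertible. So there is $I\subset\{1,\dots,D\}$ with $\#I=\#\Phi'$ such that $(b_i(y))_{i\in I,\,y\in\Phi'}$ is invertible.

Let $m$ be a large integer. Implied constants may depend on all the choices above, but not on $m$. Put
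\[
 k=\lfloor(1-\alpha)m\rfloor,\qquad n=\lceil m/\log(1/\epsilon)\rceil .
\]
Then $\delta^n\leq(Re^A)^{-m}$ and $\epsilon^n\gg e^{-m}$.

\smallskip
\emph{Many $p$-adic polynomials are small on $Z$.} For $G\in\bigoplus_{i\in I}\bbQ_p[t]_{\leq k}\,b_i$, let $G^\flat$ be obtained from $\phi^nG$ by truncating all coordinates at degree $m$. We have $\|\phi^nG\|_{R'}\ll R'^{\,k}\|G\|_1$, and hence
\begin{equation}\label{eq:tail}
 \|\phi^nG-G^\flat\|_R\ll R'^{\,k}(R/R')^m\|G\|_1\leq e^{-(A+2)m}\|G\|_1 .
\end{equation}
On $Z$ we have $|\phi^nG|\ll\delta^nR^k\|G\|_1$. So for some constant $C$,
\begin{equation}\label{eq:small}
 \sup_Z|G^\flat|\leq Ce^{-Am}\|G\|_1 .
\end{equation}
By the choice of $I$ we have $\max_{\Phi'}|G|\gg\|G\|_1$, and thus $\|\phi^nG\|_1\gg\epsilon^n\|G\|_1$. Together with \eqref{eq:tail} this gives
\begin{equation}\label{eq:norm}
 e^{-m}\|G\|_1\ll\|G^\flat\|_1\ll\|G\|_1 .
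\end{equation}

\smallskip
\emph{Siegel's lemma.} Let $L=\bigoplus_{i\leq D}\bbZ[t]_{\leq m}\,b_i$, a lattice of rank $r=D\binom{m+d}{d}$. Let $L'\subset L$ consist of the elements that are bounded by $Ce^{-Am}$ on $Z$. Then $L'\supset p^aL$ for some $a$ with $p^a\ll(Re^A)^m$.

By \eqref{eq:small} and \eqref{eq:norm}, a fixed $p$-power multiple of $G\mapsto G^\flat$ maps the lattice $\bigoplus_{i\in I}\bbZ_p[t]_{\leq k}\,b_i$ injectively into $L'\otimes\bbZ_p$. Its elementary divisors relative to $L\otimes\bbZ_p$ are $\ll e^m$. Its rank is $r'=\#I\binom{k+d}{d}$, and $r'\geq(1-(d+2)\alpha)r$ for large $m$. Therefore
\[
 \log[L:L']\leq r'm+(r-r')(A+\log R)m+O(r)\leq r\,(2m+O(1)).
\]
By the box principle, $L'$ contains a nonzero element $\Theta$ whose coefficients are $\ll e^{2m}$.

\smallskip
\emph{The product formula.} Let $\wt x$ satisfy (1) and (2), and let $x_j$ be its image in $S_j$. The $b_i$ are integral over $\bbQ[t]$, so the numbers $b_i(x_j)$ have height $O(1)$, uniformly in $\wt x$.

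A proportion $\theta$ of the $p$-adic conjugates of $x_j$ lies over $v$. By (1), a proportion of at most $H/\log R\leq\theta/2$ lies outside $U_j(R)$. By (2), a proportion of at least $\theta/2$ therefore lies in $Z$.

Suppose that $\Theta(x_j)\neq0$. We use the bound $Ce^{-Am}$ at these conjugates and the triangle inequality at all other places. The product formula gives
\[
 0\leq(H+2)m-\tfrac{\theta}{2}Am+O(\log m)=-m+O(\log m).
\]
This fails for large $m$, independently of $\wt x$. So $\Theta$ vanishes at all the points $x_j$. Since $S_j$ is integral and finite over $S$, the image of the zero locus of $\Theta$ is a proper closed subset of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
A de Rham extension of nonnegative sheaves is nonnegative, so $(\bbE/\bbE^+)^+=0$. Replacing $\bbE$ by this quotient, we may assume that $\bbE^+=0$. After increasing $H$, we may assume that $h(t(x))\leq H$ for the points in question.

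Let $P$ be the compact set of primitive vectors in a lattice of $E$. For $e\in P$, take $v$ from Lemma \ref{lem:period} and $R'$ from Proposition \ref{prop:siegel}. Take the functions $f_{e'}$ on $\wt U^v(R')$, and let $\delta$ and $Z_e\subsetneq S$ be given by Proposition \ref{prop:siegel} applied to $f_e$. The set $P_e=\{e'\in P\ |\ \sup|f_{e'}-f_e|\leq\delta\}$ is a neighbourhood of $e$. Finitely many of these neighbourhoods cover $P$.

Let $x$ be one of our points with $(\bbE_x)^+\neq0$. A lift $\wt x$ identifies $\bbE_x$ with $E$. Choose $e'\in P\cap(\bbE_x)^+$ and one of the finitely many $P_e$ that contains it. The representation $(\bbE_x)^+$ is nonnegative at every place above $p$. So $f_{e'}(\tau\wt x)=0$ whenever $\tau\wt x\in\wt U^v(R')$, and then $|f_e(\tau\wt x)|\leq\delta$. Hence $x\in Z_e$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Subvarieties with dense torsion}

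\begin{proof}[Proof of Theorem \ref{thm:special}]
Rational equivalence specializes in smooth families. So the $\Qbar$-Zariski closure of a Ceresa torsion point consists of Ceresa torsion points. Let $T_0$ be the $\Qbar$-Zariski closure of $T$. It follows that the Ceresa torsion points of $T_0(\Qbar)$ are Zariski dense in $T_0$.

Fix a prime $p$. Choose a smooth geometrically connected quasi-projective variety $S$ over a number field $F$, generically finite and dominant over $T_0$, that carries a family of pairs $(C,\xi)$. After a finite \'etale cover and an extension of $F$, we may assume that $\bbE_p$ has connected algebraic monodromy group and that the fibre at some point of $S(F)$ is Ceresa torsion. The stalk of $\bbE_p$ at this point is split, and hence de Rham. By the rigidity theorem of Liu and Zhu \cite{LZ}, a local system on a connected smooth rigid variety is de Rham once one classical stalk is. So $\bbE_p$ is de Rham on each $S_{F_v}$ with $v\mid p$.

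By Proposition \ref{prop:reduction} and Theorem \ref{thm:bounded}, there is $y\in S(\Qbar)$ such that $\bbE_{p,y}$ splits and $(\bbE_{p,y})^+=(\bbE_p^+)_y$. The invariant lift of $1$ spans a nonnegative representation. Hence $\bbE_p^+$ surjects onto $\bbQ_p$, and $\bbE_p$ splits modulo $\bbE_p^+\cap\bbV_p$. With $W$ as in Lemma \ref{lem:W}, we conclude that
\[
 W\otimes\bbQ_p\subset\bbE_p^+ .
\]

The Hodge substructure $W_y\subset V_y$ is the image of a projector given by a Hodge class on an abelian variety. Such a class is absolutely Hodge \cite{Del} and compatible with the $p$-adic comparison isomorphism \cite{Bla}. So $W_y\otimes\bbQ_p$ is stable under an open subgroup of the Galois group, and its Hodge--Tate weights are the $i$ with $\mathrm{gr}_F^{-i}W_y\neq0$. These weights are nonnegative, so $F^1W=0$. As $W$ has weight $-1$, it is of type $\{(-1,0),(0,-1)\}$.

The image of $\nu$ in $J(V/W)$ is topologically trivial and has a torsion value. By Lemma \ref{lem:fixed}(1) it is torsion. Thus some $n\nu$ is a section of the abelian scheme $J(W)$.

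The variety $T$ meets every nonempty open subset of $T_0$ that is defined over $\Qbar$. So we can restrict to a smooth irreducible locally closed subvariety $S'\subset S_\bbC$ that is generically finite and dominant over $T$. After shrinking $S'$, enlarging $n$ and replacing $W$ by a subvariation, we may assume that the multiples of $n\nu$ are Zariski dense in $J(W)|_{S'}$. The section $n\nu$ has a Zariski dense set of torsion values. Under these two conditions, the relative Manin--Mumford theorem \cite{GH} states that its Betti map is generically submersive. Hence $T$ is special.
\end{proof}

\subsection{Uniform bounds}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Let $T$ be an irreducible component of the Zariski closure of a set of Ceresa torsion curves. By Theorem \ref{thm:special}, there are a dense open subset $T^\circ\subset T$ and an integer $n\geq 1$ with $n\nu(C)\in\Jab(C)$ for all $C\in T^\circ$. Apply this first to the set of all Ceresa torsion curves, then to those not yet covered, and so on. The dimension of the Zariski closure drops at each step.

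We obtain finitely many locally closed subsets $T_i^\circ$ that cover all Ceresa torsion curves, together with integers $n_i$. Take $N(g)=\prod n_i$. The Ceresa torsion curves with $\Jab(C)=0$ then lie in the zero locus of $N(g)\nu$, which is algebraic \cite{BP13}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:degree}]
Keep the notation of the previous proof, and let $T_i$ be the closure of $T_i^\circ$. Suppose that $T$ meets $T_i^\circ$. Then $T\not\subset T_i$. Otherwise a very general point of $T$ would lie in $T_i^\circ$ and satisfy $\Jab=0$, so $n_i\nu$ would vanish on $T$.

Choose $d_i$ such that $T_i$ is cut out by forms of degree $d_i$. One of these forms does not vanish identically on $T$. By B\'ezout's theorem, $T\cap T_i^\circ$ lies in a proper closed subset of $T$ of degree at most $d_i\deg T$. We may take $c(g)=\sum d_i$.
\end{proof}

\begin{thebibliography}{BDDS26}

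\bibitem[Bei87]{Bei} A. Beilinson, \emph{Height pairing between algebraic cycles}, Lecture Notes in Math. 1289 (1987), 1--25.

\bibitem[BDDS26]{BDDS} T. Bhatnagar, S. Devadas, T. D'Nelly-Warady and P. Srinivasan, \emph{Covers of curves, Ceresa cycles, and unlikely intersections}, arXiv:2603.01445.

\bibitem[Bla94]{Bla} D. Blasius, \emph{A $p$-adic property of Hodge classes on abelian varieties}, in: Motives, Proc. Sympos. Pure Math. 55, Part 2 (1994).

\bibitem[Bou02]{Bou} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002).

\bibitem[BP13]{BP13} P. Brosnan and G. Pearlstein, \emph{On the algebraicity of the zero locus of an admissible normal function}, Compos. Math. 149 (2013).

\bibitem[BP19]{BP19} P. Brosnan and G. Pearlstein, \emph{Jumps in the Archimedean height}, Duke Math. J. 168 (2019).

\bibitem[CS17]{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

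\bibitem[Del82]{Del} P. Deligne, \emph{Hodge cycles on abelian varieties}, Lecture Notes in Math. 900 (1982).

\bibitem[DGH21]{DGH} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).

\bibitem[GGK21]{GGK} Z. Gao, T. Ge and L. K\"uhne, \emph{The uniform Mordell--Lang conjecture}, arXiv:2105.15085.

\bibitem[GH23]{GH} Z. Gao and P. Habegger, \emph{The relative Manin--Mumford conjecture}, arXiv:2303.05045.

\bibitem[GZ24]{GZ} Z. Gao and S.-W. Zhang, \emph{Heights of Ceresa and Gross--Schoen cycles}, arXiv:2407.01304.

\bibitem[SGA1]{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224 (1971).

\bibitem[Hai24]{Hai} R. Hain, \emph{The rank of the normal functions of the Ceresa and Gross--Schoen cycles}, arXiv:2408.07809.

\bibitem[HM05]{HM} R. Hain and M. Matsumoto, \emph{Galois actions on fundamental groups of curves and the cycle $C-C^-$}, J. Inst. Math. Jussieu 4 (2005).

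\bibitem[HR04]{HR} R. Hain and D. Reed, \emph{On the Arakelov geometry of moduli spaces of curves}, J. Differential Geom. 67 (2004).

\bibitem[HLY26]{HLY} Z. Han, W. Luo and J. Yu, \emph{Uniform Mordell--Lang conjecture for semiabelian varieties}, arXiv:2609.17233.

\bibitem[Hul26]{Hul} N. Hultberg, \emph{New gap principle for semiabelian varieties using globally valued fields}, arXiv:2601.04972.

\bibitem[dJ13]{dJ} R. de Jong, \emph{Second variation of Zhang's $\lambda$-invariant on the moduli space of curves}, Amer. J. Math. 135 (2013).

\bibitem[dJS21]{dJS} R. de Jong and F. Shokrieh, \emph{Jumps in the height of the Ceresa cycle}, arXiv:2104.10060.

\bibitem[KT24]{KT} M. Kerr and S. Tayou, \emph{On the torsion locus of the Ceresa normal function}, arXiv:2406.19366.

\bibitem[LS25]{LS} J. Laga and A. Shnidman, \emph{Ceresa cycles of bielliptic Picard curves}, J. Reine Angew. Math. (2025).

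\bibitem[LV20]{LV} B. Lawrence and A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).

\bibitem[LLY26]{LLY} A. Lin, F. Lu and J. W. Yap, \emph{Uniform height gaps in arbitrary characteristics}, arXiv:2610.11905.

\bibitem[LZ17]{LZ} R. Liu and X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).

\bibitem[Pea06]{Pea} G. Pearlstein, \emph{$\mathrm{SL}_2$-orbits and degenerations of mixed Hodge structure}, J. Differential Geom. 74 (2006).

\bibitem[Sch13]{Sch13} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013); corrigendum, ibid. 4 (2016).

\bibitem[Sch15]{Sch15} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[SZ85]{SZ} J. Steenbrink and S. Zucker, \emph{Variation of mixed Hodge structure I}, Invent. Math. 80 (1985).

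\bibitem[YZ21]{YZ} X. Yuan and S.-W. Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\bibitem[Zha10]{Zha} S.-W. Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. 179 (2010).

\end{thebibliography}

\end{document}
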